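\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Smooth transonic flows with nonzero vorticity\\ at the throat of a general de Laval nozzle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the steady compressible Euler equations in two and three dimensional nozzles of arbitrary shape. We prove that a cross section is the sonic surface of a smooth flow which crosses it orthogonally with positive acceleration if and only if it is a strictly stable minimal surface with free boundary on the wall. In particular, every de Laval nozzle with a nondegenerate throat carries, near the throat, transonic flows of Meyer type with nonzero vorticity and positive acceleration, of any prescribed finite order of smoothness. No symmetry, flatness or slow variation of the nozzle is assumed. This answers a question of Weng and Xin for the Euler equations themselves. The density on the sonic surface is a positive supersolution of the Jacobi operator, and every smooth strict supersolution is realized up to an arbitrarily small error. The flows are locally unique for their entrance data. The subsonic part is obtained from a degenerate equation for the pressure, which becomes uniformly elliptic when the distance to the throat is regarded as the square of a radius in $\R^4$.
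\end{abstract}

\section{Introduction and the main results}

\subsection{The motivations}

A de Laval nozzle is built to carry a gas from subsonic to supersonic speed without a shock. In such a flow, which is said to be of Meyer type, the sonic surface stretches from wall to wall near the narrowest part of the nozzle. Meyer flows are expected to be robust, unlike the supersonic pockets studied by Morawetz \cite{Mor}. It is nevertheless hard to prove that one exists in a nozzle given in advance. The equations change type on an unknown surface, and a curved nozzle offers no explicit flow to perturb.

Wang and Xin \cite{WaX19} constructed Meyer flows near the throat of a symmetric planar nozzle $|x_2|<a(x_1)$. Their flows are irrotational and cross the sonic line at a right angle. Following Bers \cite{Bers}, such sonic points are called \emph{exceptional}. The construction needs a very flat throat, $a''(x_1)=o(x_1^2)$, which they showed to be almost necessary, and the acceleration vanishes on the sonic line. The usual nozzle, with $a''(0)>0$, is thus excluded. Weng and Xin \cite{WeX23} pointed out that the method seems hard to extend to rotational flows and to general nozzles, and raised the following question.

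\medskip
{\bf Problem.} \textit{Can the steady Euler equations in a de Laval nozzle have a smooth rotational solution of Meyer type whose acceleration is positive where it becomes sonic near the throat?}
\medskip

They answered it for a quasi two dimensional model, in which the variation of the cross section enters as a coefficient and a one dimensional transonic flow serves as a background. We answer it for the Euler equations, in two and three dimensions and for nozzles of any shape. The vorticity turns out to be what removes the flatness condition. Curved streamlines need a transverse pressure gradient. In an irrotational flow the pressure is constant on the sonic surface, so the streamlines can have no curvature where they cross it orthogonally. In a rotational flow the sonic pressure may vary, and the geometry of the nozzle tells us how to choose it.

\subsection{The steady Euler system and the throat of a nozzle}

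Let $n=2$ or $3$. A nozzle is a domain $\Omega\subset\R^n$ whose boundary contains a $C^\infty$ hypersurface $W$, the wall. Let $\nu$ be the outer unit normal of $W$, extended smoothly to a neighborhood. We consider
\begin{equation}\label{euler}
\dv(\rho u)=0,\qquad \rho\, u\cdot\nabla u+\nabla p=0\quad\text{in }\Omega,\qquad u\cdot\nu=0\quad\text{on }W,
\end{equation}
with $\rho>0$, $p=\rho^\gamma$ and $\gamma>1$. The sound speed is $c=\sqrt{\gamma\rho^{\gamma-1}}$. The Bernoulli function $B=\frac12|u|^2+\frac{c^2}{\gamma-1}$ is constant along streamlines.

A \emph{cross section} is a compact connected embedded $C^\infty$ hypersurface $\Sigma\subset\Omega\cup W$, with a unit normal field $N$, which meets $W$ transversally and exactly along its nonempty boundary $\p\Sigma$. Let $H=\dv_\Sigma N$ be its mean curvature and $\II$ its second fundamental form. A cross section is a critical point of the area precisely when $H=0$ and $\Sigma$ meets $W$ orthogonally. The second variation of the area is then (see \cite{RV})
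\[
\int_\Sigma\big(|\nabla_\Sigma\phi|^2-|\II|^2\phi^2\big)+\int_{\p\Sigma}\kappa\phi^2,\qquad \kappa=-\langle\nabla_N\nu,N\rangle .
\]
Here $\kappa$ is the curvature of the wall in the direction $N$, positive when the wall bends away from the gas. Let $\lambda_1$ be the first eigenvalue of the Jacobi operator
\[
L=-\Delta_\Sigma-|\II|^2,\qquad\text{with the boundary condition }\ \p_\nu\phi+\kappa\phi=0 .
\]
Its first eigenfunction $\phi_1$ is positive up to $\p\Sigma$.

\begin{definition}
A cross section $\Sigma$ is a \emph{nondegenerate throat} if $H=0$, $\Sigma$ meets $W$ orthogonally, and $\lambda_1>0$. In other words, $\Sigma$ is a strictly stable minimal surface with free boundary on $W$.
\end{definition}

This is the form that the conditions $a'(0)=0$, $a''(0)>0$ take for a general nozzle. The throat need not be planar or simply connected.

If $\Sigma$ meets $W$ orthogonally, we fix a smooth vector field which is tangent to $W$ and equals $N$ on $\Sigma$. Its flow identifies a neighborhood of $\Sigma$ in $\Omega\cup W$ with $[-x_0,x_0]\times\Sigma$, and we write $(x,y)$ for the points of this product. The wall is $\{y\in\p\Sigma\}$. On $\Sigma=\{x=0\}$ we have $\p_x=\nabla x=N$, and the Euclidean metric is $dx^2+g_\Sigma$. Set $\Omega_\delta=[-\delta,\delta]\times\Sigma$.

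\subsection{The geometry of exceptional sonic surfaces}

We use the Mach vector and the logarithm of the density as unknowns:
\[
m=\frac uc,\qquad P=\log\rho,\qquad D=m\cdot\nabla,\qquad \beta=\frac{\gamma-1}{2}.
\]
The differential equations in \eqref{euler} become
\begin{equation}\label{mach}
\Theta:=\dv m+(1+\beta)DP=0,\qquad \mc M:=Dm+\nabla P+\beta(DP)m=0 .
\end{equation}
Three identities will be used throughout. First, let $(m,P)\in C^2$ satisfy $\mc M=0$. Then
\begin{align*}
D\dv m&=-\Delta P-\beta D^2P-\beta(DP)\dv m-\tr\big((\nabla m)^2\big),\\
D^2P&=\nabla^2P(m,m)-|\nabla P|^2-\beta(DP)^2 .
\end{align*}
Substituting $\dv m=\Theta-(1+\beta)DP$, we obtain
\begin{equation}\label{DTheta}
D\Theta+\beta(DP)\Theta=-\mc Q,\qquad
\mc Q:=\Delta P-\nabla^2P(m,m)+|\nabla P|^2-\beta^2(DP)^2+\tr\big((\nabla m)^2\big).
\end{equation}
Second, suppose that $m=N$ and $\mc M=0$ on a cross section $\Sigma$. Then $\nabla_Nm=-\nabla_\Sigma P-(1+\beta)(\p_NP)N$ there, while the tangential derivatives of $m$ are those of $N$ and are orthogonal to $N$. Hence $\tr((\nabla m)^2)=(1+\beta)^2(\p_NP)^2+|\II|^2$, and on $\Sigma$
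\begin{equation}\label{onSigma}
\begin{cases}
\Theta=H,\qquad \p_N|m|^2=-(\gamma+1)\p_NP,\qquad \p_N\log|u|=-\p_NP,\\
\mc Q=\Delta_\Sigma P+H\p_NP+|\nabla_\Sigma P|^2+|\II|^2+(\gamma+1)(\p_NP)^2 .
\end{cases}
\end{equation}
Third, for any pair $(m,P)$ the function $m_\nu=m\cdot\nu$ satisfies
\begin{equation}\label{wall}
Dm_\nu+\beta(DP)m_\nu=\mc M\cdot\nu-\mc B,\qquad \mc B:=\p_\nu P-\langle\nabla_m\nu,m\rangle .
\end{equation}

\begin{proposition}\label{nec}({\bf The sonic surface is a stable minimal surface.})
Let $(\rho,u)$ be a solution of \eqref{euler}, of class $C^2$ up to the wall near a cross section $\Sigma$, such that $u=cN$ on $\Sigma$. Let $A=\p_N\log|u|$ on $\Sigma$.
\begin{enumerate}[(a)]
\item $\Sigma$ meets $W$ orthogonally, $H=0$, and
\begin{equation}\label{jacobi}
L\rho=(\gamma+1)A^2\rho\quad\text{on }\Sigma,\qquad \p_\nu\rho+\kappa\rho=0\quad\text{on }\p\Sigma .
\end{equation}
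Consequently $\min A^2\le\lambda_1/(\gamma+1)\le\max A^2$, and $\lambda_1>0$ unless $A\equiv0$.
\item On $\Sigma$ we have $|\curl u|=\frac{\gamma+1}{2}c\,|\nabla_\Sigma\log\rho|$. If $A>0$, then $\curl u\neq0$ almost everywhere on $\Sigma$. If the flow is irrotational, then $A$, $\II$ and $\kappa$ vanish identically.
\item $\Sigma$ has the least area among the cross sections homologous to it, relative to $W$, in the region occupied by the flow.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Since $u$ is tangent to $W$, we have $N\cdot\nu=0$ on $\p\Sigma$. By \eqref{onSigma}, $H=0$ and $A=-\p_NP$. By \eqref{DTheta}, $\mc Q=0$, and multiplying the formula for $\mc Q$ in \eqref{onSigma} by $\rho=e^P$ gives the first equation in \eqref{jacobi}. By \eqref{wall}, $\mc B=0$ on $W$, and on $\p\Sigma$ this is the second equation. Testing \eqref{jacobi} with $\phi_1$ gives $\lambda_1\int_\Sigma\rho\phi_1=(\gamma+1)\int_\Sigma A^2\rho\phi_1$, which proves the remaining claims.

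(b) The tangential part of $u$ vanishes on $\Sigma$, so the vorticity two-form vanishes on $T\Sigma$. Its contraction with $u$ is $-\nabla B$, and $B=\frac{\gamma+1}{2(\gamma-1)}c^2$ on $\Sigma$. This gives the formula. Almost everywhere on the set $\{\nabla_\Sigma\rho=0\}$ we have $\Delta_\Sigma\rho=0$, and so $|\II|^2+(\gamma+1)A^2=0$ by \eqref{jacobi}. If $A>0$, this set has measure zero. If $\curl u=0$, it is all of $\Sigma$, and \eqref{jacobi} also gives $\kappa=0$.

(c) For a fixed value of $B$, the mass flux $\rho|u|$ is largest when $|u|=c$. Call this maximum $j_*(B)$. The field $\rho u/j_*(B)$ is divergence free, because $u\cdot\nabla B=0$. It is tangent to $W$, has length at most one, and equals $N$ on $\Sigma$. Its flux through a homologous cross section $\Sigma'$ is therefore equal to $|\Sigma|$ and at most $|\Sigma'|$.
\end{proof}

\begin{remark}
Parts of Proposition \ref{nec} are known. The condition $H=0$ appears in \cite{LSV}, and for potential flows it is usually attributed to Nikol'skii. For planar potential flows, the location of an exceptional sonic line and the flatness of the wall are studied in \cite{WaX16,WaX19}. The link between positive supersolutions of $L$ and stability is classical \cite{FS}. We have not found the identity \eqref{jacobi} in the literature.
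\end{remark}

\subsection{Smooth transonic flows with nonzero vorticity in general nozzles}

Our main result is that the necessary conditions \eqref{jacobi} are the only obstruction.

\begin{theorem}\label{main}
Let $n\in\{2,3\}$ and $\gamma>1$, and let $\Sigma$ be a nondegenerate throat of a nozzle in $\R^n$. Let $f\in C^\infty(\Sigma)$ be any function such that
\begin{equation}\label{adm}
f>0,\quad Lf>0\quad\text{on }\Sigma\text{ (up to }\p\Sigma),\qquad \p_\nu f+\kappa f=0\quad\text{on }\p\Sigma ,
\end{equation}
for instance $f=\phi_1$. Then for every integer $k\ge2$ and every $\eta>0$ there exist $\delta>0$ and a solution $(\rho,u)\in C^k(\Omega_\delta)$ of \eqref{euler} with the following properties.
\begin{enumerate}[(i)]
\item The flow is subsonic for $x<0$ and supersonic for $x>0$, and $u=cN$ on $\Sigma$.
\item The acceleration is positive: $u\cdot\nabla|u|>0$ in $\Omega_\delta$.
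\item The vorticity is nonzero almost everywhere on $\Sigma$.
\item $\|\rho-f\|_{C^2(\Sigma)}<\eta$.
\end{enumerate}
\end{theorem}

Together with Proposition \ref{nec}, this gives a complete characterization.

\begin{corollary}\label{iff}
Let $\Sigma$ be a cross section and $k\ge2$. There is a $C^k$ solution of \eqref{euler} near $\Sigma$ with $u=cN$ and $u\cdot\nabla|u|>0$ on $\Sigma$ if and only if $\Sigma$ is a nondegenerate throat.
\end{corollary}

The next theorem shows that such a flow is locally determined by its Bernoulli function and its direction at the entrance, and that it attracts the unsteady flows which stay near it. Nothing is prescribed at the exit.

\begin{theorem}\label{stab}
Let $(\bar\rho,\bar u)$ be a flow as in Corollary \ref{iff}. For every sufficiently small $\delta>0$ there are constants $\eta_0,\omega_0,C>0$ with the following property. Let $(\rho,u)$ be a Lipschitz solution of the unsteady isentropic Euler equations in $[0,T]\times\Omega_\delta$, with $u\cdot\nu=0$ on $W$, and suppose that $Y=(\rho-\bar\rho,u-\bar u)$ satisfies $|Y|\le\eta_0$. Then for $0\le t\le T$,
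\[
\|Y(t)\|_{L^2(\Omega_\delta)}^2\le Ce^{-\omega_0t}\|Y(0)\|_{L^2(\Omega_\delta)}^2+C\sup_{[0,t]}\int_{\{x=-\delta\}}\Big(|B-\bar B|^2+\Big|\frac u{|u|}-\frac{\bar u}{|\bar u|}\Big|^2\Big).
\]
In particular, $(\bar\rho,\bar u)$ is the only steady Lipschitz flow with $|Y|\le\eta_0$ which has the same values of $B$ and $u/|u|$ on $\{x=-\delta\}$.
\end{theorem}

\begin{remark}
A planar cross section which meets the wall orthogonally is a nondegenerate throat as soon as $\kappa\ge0$ and $\kappa\not\equiv0$. So Theorem \ref{main} applies to the planar nozzles $|x_2|<a(x_1)$ and $0<x_2<a(x_1)$, and to the nozzles $\{(x_2,x_3)\in a(x_1)\mc D\}$ with $\mc D$ smooth, bounded and strictly star-shaped about the origin, whenever $a'(0)=0<a''(0)$. The curvature $a''(0)$ may be arbitrarily large. For $0<x_2<a(x_1)$, the eigenvalue $\lambda_1$ is the least positive root of $\sqrt{\lambda}\tan(a(0)\sqrt{\lambda})=a''(0)$, and the choice $f=\phi_1$ makes $A^2$ close to $\lambda_1/(\gamma+1)$. When $a(0)a''(0)$ is small, this is approximately the quasi one dimensional value $a''(0)/((\gamma+1)a(0))$ found in \cite{WeX23}.
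\end{remark}

\begin{remark}
Nondegeneracy is the typical case. Any cross section of locally least area has $\lambda_1\ge0$. Moving the wall outward by $\e x^2$ increases $\kappa$ by $2\e$, and so makes $\lambda_1$ positive. Conversely, by the implicit function theorem, a nondegenerate throat persists under small smooth perturbations of the wall.
\end{remark}

\begin{remark}
Theorem \ref{main} extends to the full Euler system of a polytropic gas by the substitution principle of Munk and Prim \cite{MP}. If $\Lambda>0$ is constant along streamlines, then $(\Lambda^{-2}\rho,\Lambda u,p)$ solves that system and has the same Mach vector. Hence the entropy on $\Sigma$ can be prescribed arbitrarily. In this setting \eqref{jacobi} holds with $p^{1/\gamma}$ in place of $\rho$.
\end{remark}

\begin{remark}
Like the main theorem of \cite{WaX19}, Theorem \ref{main} concerns a neighborhood of the throat. The length $\delta$ depends on the nozzle and on $f$, $k$ and $\eta$. The incoming flow is produced by the construction, and its vorticity is in general large. We do not claim existence in a long nozzle, or for freely prescribed entrance data.
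\end{remark}

The mathematical study of the nozzle problem goes back to Frankl \cite{Fra}; see \cite{Bers} for the classical theory. Kuz'min \cite{Kuz} used multipliers in the spirit of Friedrichs \cite{Fri} to perturb an accelerating potential flow whose existence is assumed. The recent constructions of rotational transonic flows perturb explicit backgrounds. These are the one dimensional flows of the model in \cite{WeX23}, flows in a straight cylinder driven by an external force \cite{WeX24} or by an electric field \cite{BDX}, and spiral flows between coaxial cylinders \cite{WXY,WY}. The time asymptotic stability of quasi one dimensional transonic flows is studied in \cite{OS}. For the Euler equations in a given solid nozzle, the closest result that we know is that of Wang and Xin \cite{WaX19}. As they do, we treat the two sides of the sonic surface separately. The analysis on each side is different, and has three main ingredients.

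\begin{enumerate}[(i)]
\item There is no background flow. We replace it by a power series in $x$ which is determined by the sonic density. The slip condition imposes infinitely many conditions on that density at $\p\Sigma$. They form a triangular system, which we solve by a small modification of $f$ near $\p\Sigma$.

\item On the subsonic side we replace the continuity equation by the second order equation $\mc Q=0$, and we integrate the momentum equation \emph{backward} from the throat, starting from $m=N$. The continuity equation is recovered because $\Sigma$ is minimal. With $t$ the distance to the throat, the linearization of $\mc Q=0$ is modeled on $\alpha(y)(t\p_t^2+2\p_t)+\Delta_\Sigma$, where $\alpha=(\gamma+1)A$. For $t=|z|^2$, $z\in\R^4$, this operator is uniformly elliptic. The two derivatives gained from the Schauder estimate make up for the loss in the transport equation. Pressure equations with a Neumann condition are familiar from unsteady flow \cite{BdV}, and adding variables to remove a degeneracy is an idea from axially symmetric potential theory \cite{Wei}.

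\item On the supersonic side the equations form a symmetric hyperbolic system with $x$ as time. It degenerates at $x=0$, and the wall is characteristic. Since the acceleration is positive, the weight $x^{-\mu}$ plays the part of the usual exponential weight. The missing derivatives are recovered from the vorticity, as in Schochet \cite{Sch}.
\end{enumerate}

Section \ref{sub} constructs the flow upstream of the throat. Section \ref{sup} continues it downstream and proves Theorem \ref{main}. Theorem \ref{stab} is proved in Section \ref{uni}.

\section{The construction of the subsonic-sonic flows}\label{sub}

In this section and the next, $\Sigma$, $f$ and $\eta$ are as in Theorem \ref{main}. We first prove the following result.

\begin{theorem}\label{subthm}
There is a $C^\infty$ pair $(\bar m,\bar P)$ near $\Sigma$, with $\bar m$ tangent to $W$ and
\begin{equation}\label{barprop}
\bar m=N,\quad \mc M(\bar m,\bar P)=0,\quad \p_x\bar P<0\quad\text{on }\Sigma,\qquad \|e^{\bar P}-f\|_{C^2(\Sigma)}<\eta/2,
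\end{equation}
which has the following property. For every integer $l\ge2$ and every sufficiently small $\e>0$, the system \eqref{mach} has a $C^l$ solution on $[-\e^2,0]\times\Sigma$ such that $m\cdot\nu=0$ on $W$, $m=N$ on $\Sigma$, and
\[
\|(m,P)-(\bar m,\bar P)\|_{C^l([-\e^2,0]\times\Sigma)}\le C_l\,\e^3 .
\]
\end{theorem}

It will matter in Section \ref{sup} that $(\bar m,\bar P)$ does not depend on $l$.

\subsection{The reformulation of the problem}

We write a vector field as $m=m^x\p_x+m'$, where $m^x=m\cdot\nabla x$ and $m'(x,\cdot)$ is a vector field on $\Sigma$. Then $m$ is tangent to $W$ if and only if $m'$ is tangent to $\p\Sigma$. The symbol $\nabla_y$ denotes covariant differentiation on $(\Sigma,g_\Sigma)$ at fixed $x$. In $\p_xm$ and $\nabla_ym$, we regard $m$ as an $\R^n$-valued function. If $m^x>0$, the equation $\mc M=0$ reads
\begin{equation}\label{trans}
\p_xm+b(m)\cdot\nabla_ym=\mc F,\qquad b(m)=\frac{m'}{m^x},\qquad \mc F=-\frac{\nabla P+\beta(DP)m}{m^x}.
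\end{equation}
Here $\mc F=\mc F_1P_x+\mc F_2\nabla_yP$, with $\mc F_1,\mc F_2$ smooth functions of $(x,y,m)$. Use \eqref{trans} to eliminate $\p_xm$ from $\mc Q$. The result is
\begin{equation}\label{Qtilde}
\tilde{\mc Q}=a^{xx}P_{xx}+2a^{xy}\cdot\nabla_yP_x+a^{yy}:\nabla_y^2P+G(x,y,m,\nabla_ym,P_x,\nabla_yP).
\end{equation}
The function $G$ is smooth, and the coefficients $a=a(x,y,m)$ are the components of $I-m\otimes m$ in the coordinates $(x,y)$. In particular $a^{xx}=|\nabla x|^2-(m^x)^2$. If $m=N$ on $\Sigma$, then \eqref{onSigma} and $H=0$ show that, at $x=0$,
\begin{equation}\label{at0}
a^{xx}=0,\quad a^{xy}=0,\quad a^{yy}=g_\Sigma^{-1},\quad G=(\gamma+1)P_x^2+|\nabla_\Sigma P|^2+|\II|^2 .
\end{equation}

The iterates below will not be tangent to the wall, so we need a projection. Let $d(y)$ be the distance in $\Sigma$ to $\p\Sigma$. Choose $d_0>0$ so that $d$ and the nearest point map $\pi$ onto $\p\Sigma$ are smooth on $\{d\le d_0\}$. Let $\vartheta$ be a smooth function on $[0,\infty)$ which equals $1$ near $0$ and is supported in $[0,1)$. For an $\R^n$-valued function $w$, put
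\[
\Pi w(x,y)=w(x,y)-\vartheta\big(d(y)/d_0\big)\,\big((w\cdot\nu)\nu\big)(x,\pi(y)).
\]
Then $\Pi w=w-(w\cdot\nu)\nu$ on $W$, and $\Pi w=w$ on every slice $\{x=\text{const}\}$ on which $w$ is tangent to $W$.

\begin{lemma}\label{equiv}
Let $(m,P)\in C^2([-\delta,0]\times\Sigma)$, with $m^x>0$ and $(\Pi m)^x>0$, satisfy
\begin{equation}\label{reform}
\begin{cases}
\p_xm+b(\Pi m)\cdot\nabla_ym=\mc F,\qquad \tilde{\mc Q}=0,\\
\mc B=0\ \text{ on }W,\qquad m=N\ \text{ on }\Sigma .
\end{cases}
\end{equation}
Then $m\cdot\nu=0$ on $W$, and \eqref{mach} holds.
\end{lemma}

\begin{proof}
On $W$, the field $\Pi m=m-m_\nu\nu$ is tangent to $W$, and the first equation gives
\[
(\Pi m)\cdot\nabla m_\nu=-\frac{(\Pi m)^x}{m^x}\big(\p_\nu P+\beta(DP)m_\nu\big)+\langle\nabla_{\Pi m}\nu,m\rangle .
\]
Since $\p_\nu P=\langle\nabla_m\nu,m\rangle$, the right hand side is bounded by $C|m_\nu|$. As $m_\nu=0$ on $\p\Sigma$, Gronwall's inequality gives $m_\nu=0$ on $W$. Hence $\Pi m=m$, $\mc M=0$ and $\mc Q=\tilde{\mc Q}=0$. By \eqref{DTheta}, $\Theta$ satisfies a homogeneous linear equation along streamlines. Every streamline reaches $\Sigma$, where $\Theta=H=0$ by \eqref{onSigma}. So $\Theta=0$.
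\end{proof}

\subsection{The construction of the approximate solution}

\begin{lemma}\label{approx}
There is a $C^\infty$ pair $(\bar m,\bar P)$ near $\Sigma$, with $\bar m$ tangent to $W$ and satisfying \eqref{barprop}, for which $\mc M$, $\tilde{\mc Q}$ and $\mc B|_W$ vanish to infinite order at $x=0$. With $\alpha(y)=-(\gamma+1)\p_x\bar P(0,y)>0$, this pair satisfies
\begin{equation}\label{alpha}
a^{xx}=-\alpha x+O(x^2),\qquad \frac{\p G}{\p P_x}=-2\alpha+O(x).
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1. The power series.} We look for formal series $P=\sum P_j(y)x^j$ and $m=\sum m_j(y)x^j$ with $m_0=N$. Let $P_0$ be any smooth function with $Le^{P_0}>0$. By \eqref{at0}, the constant term of $\tilde{\mc Q}$ vanishes if $P_1$ is the negative root of
\begin{equation}\label{P1}
(\gamma+1)P_1^2=-\Delta_\Sigma P_0-|\nabla_\Sigma P_0|^2-|\II|^2=e^{-P_0}Le^{P_0}.
\end{equation}
Put $\alpha=-(\gamma+1)P_1$. The coefficient of $x^j$ in \eqref{trans} expresses $m_{j+1}$ in terms of $P_{j+1}$ and of $m_i,P_i,\nabla_ym_i,\nabla_yP_i$ with $i\le j$. In particular $m_1\cdot N=\alpha/2$. We have $a^{xx}=|\nabla x|^2(1-(m\cdot{\bf n})^2)$ with ${\bf n}=\nabla x/|\nabla x|$, and $N\cdot\p_x{\bf n}=0$ on $\Sigma$. Together with \eqref{at0}, this gives \eqref{alpha}. Therefore, for $j\ge1$, the coefficient of $x^j$ in $\tilde{\mc Q}$ is
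\begin{equation}\label{rec}
-(j+1)(j+2)\,\alpha P_{j+1}+\Delta_\Sigma P_j+R_j,
\end{equation}
where $R_j$ is a smooth function of $y$, of $m_i,P_i,\nabla_ym_i,\nabla_yP_i$ with $i\le j$, and of $\nabla_y^2P_i$ with $i<j$. We define $P_{j+1}$ by requiring \eqref{rec} to vanish. Thus $P_0$ determines both series.

{\it Step 2. The wall condition.} Say that a quantity has order $i$ if it is a smooth function of $y$ and of the derivatives of $P_0$ at $y$ of order at most $i$. By induction, $P_j$ and $m_j$ have order $2j$, and $R_j$ has order $2j+1$. Differentiating \eqref{P1} and then using \eqref{rec} inductively, we find
\begin{equation}\label{lead}
\nabla_\Sigma P_j=\frac{\nabla_\Sigma\Delta_\Sigma^jP_0}{j!\,(j+1)!\,\alpha^j}+(\text{terms of order }2j),\qquad j\ge1 .
\end{equation}
On $\p\Sigma$ we have $\nu^x=0$, and $\nu$ is the outer conormal $\nu_0$ of $\p\Sigma$. So the coefficient of $x^j$ in $\mc B|_W$ is $\p_{\nu_0}P_j$ plus terms of order $2j$. For $j=0$ it equals $\p_{\nu_0}P_0+\kappa$. For $j\ge1$, by \eqref{lead}, it is a nonzero multiple of $\p_d^{2j+1}P_0$ plus an expression in the boundary values of $\p_d^iP_0$, $i\le2j$, and their derivatives along $\p\Sigma$. Take
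\[
P_0=\log f+\sum_{j\ge1}\vartheta(d/r_j)\,d^{2j+1}\,\psi_j\circ\pi,\qquad 0<r_j\le d_0 .
\]
The coefficient with $j=0$ vanishes by \eqref{adm}. We can choose $\psi_1,\psi_2,\dots\in C^\infty(\p\Sigma)$ successively so that all the others vanish, and these functions do not depend on the $r_j$. The $j$-th term of the sum has $C^{2j}$ norm $O(r_j)$. If the $r_j$ are small enough, the sum converges in $C^\infty$ and is as small as we wish in $C^2$. Then $Le^{P_0}>0$ and $\|e^{P_0}-f\|_{C^2}<\eta/2$.

{\it Step 3. Summation.} By Borel's lemma there is a smooth pair $(m,\bar P)$ with the Taylor series just constructed. By \eqref{wall}, on $W$,
\[
(\Pi m)\cdot\nabla m_\nu+\big(\p_\nu m_\nu+\beta D\bar P\big)m_\nu=O(|x|^\infty),\qquad m_\nu|_{x=0}=0 .
\]
So $m_\nu|_W$ vanishes to infinite order at $x=0$. The field $\bar m=\Pi m$ is tangent to $W$ and has the same Taylor series as $m$.
\end{proof}

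\subsection{The Schauder estimate for the linear degenerate equation}

Let $\BB_r$ be the ball of radius $r$ about the origin in $\R^4$. For small $\e>0$ we set
\[
x=-\e^2t,\qquad t=|z|^2,\qquad z\in\overline{\BB_2}.
\]
In this way we identify functions on $[-4\e^2,0]\times\Sigma$ with functions on $\overline{\BB_2}\times\Sigma$ which are radial in $z$. In each chart of a fixed finite atlas of $\Sigma$ we put $y=\e\hat y$, and we write $\hat\nabla=\e\nabla_y$. For $\sigma\in\{\frac12,\frac32,\dots\}$, let $\|\cdot\|_\sigma$ be the H\"older norm $C^\sigma$ in the variables $(z,\hat y)$ on $\overline{\BB_2}\times\Sigma$, or on $\overline{\BB_2}\times\p\Sigma$ for boundary terms. Tensors on $\Sigma$ are measured by their components in the fixed atlas.

The constants below do not depend on $\e$. Products, compositions with smooth functions and the operator $\Pi$ obey the usual bounds in these norms. A fixed smooth function of $(x,y)$ which is $O(|x|^j)$ has the form $\e^{2j}t^j\phi$ with $\|\phi\|_\sigma\le C$.

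For radial functions, $\Delta_zv=4(tv_{tt}+2v_t)$. Integrating $(t^2v_t)_t=\frac t4\Delta_zv$, we get
\[
v_t(z,y)=\frac14\int_0^1\tau\,(\Delta_zv)(\sqrt\tau z,y)\,d\tau .
\]
Also $tv_t=\frac12z\cdot\nabla_zv$, and $w/t=\int_0^1w_t(\sqrt\tau z,y)\,d\tau$ if $w=0$ at $t=0$. Hence
\begin{equation}\label{calc}
\|v_t\|_\sigma+\|tv_{tt}\|_\sigma+\|tv_t\|_{\sigma+1}\le C\|v\|_{\sigma+2},\qquad \|w/t\|_\sigma\le C\|w_t\|_\sigma\quad\text{if }w|_{t=0}=0 .
\end{equation}

The model operator is
\[
\mc L=\frac{\alpha(y)}4\Delta_z+\e^2\Delta_\Sigma ,
\]
which acts on radial functions as $\alpha(t\p_t^2+2\p_t)+\e^2\Delta_\Sigma$. Fix a radial function $\chi\in C_c^\infty(\BB_2)$ which equals $1$ on $\BB_1$.

\begin{lemma}\label{schauder}
Let $\mc R$ and $\mc S$ be radial, with $\|\mc R\|_\sigma+\|\mc S\|_{\sigma+1}<\infty$. The problem
\begin{equation}\label{lin}
\begin{cases}
\mc Lv=-\chi\mc R&\text{in }\BB_3\times\Sigma,\\
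\e\p_{\nu_0}v=-\chi\mc S&\text{on }\BB_3\times\p\Sigma,\\
v=0&\text{on }\p\BB_3\times\Sigma
\end{cases}
\end{equation}
has a unique weak solution. It is radial, and $\|v\|_{\sigma+2}\le C(\|\mc R\|_\sigma+\|\mc S\|_{\sigma+1})$.
\end{lemma}

\begin{proof}
Since $\alpha$ does not depend on $z$, the operator is in divergence form. The Lax--Milgram lemma gives a unique weak solution, which is radial by uniqueness. Let $\phi\ge0$ be smooth and supported in $[0,1)$, with $\phi'(0)=-1$, and put $\Phi=C_0(9-|z|^2)+\phi(d/\e)$. Then $\Phi\ge0$ and $\e\p_{\nu_0}\Phi=1$. Also $\mc L\Phi=-2C_0\alpha+O(1)\le-1$ for a large constant $C_0$ independent of $\e$. By the weak maximum principle,
\[
|v|\le\big(\sup|\chi\mc R|+\sup|\chi\mc S|\big)\Phi .
\]
In the variables $(z,\hat y)$, the operator $\mc L$ is uniformly elliptic and the boundary operator is uniformly oblique, with coefficients bounded in every $C^j$. We apply the interior and boundary Schauder estimates \cite[Chapter 6]{GT} on balls of a fixed small radius centered in $\overline{\BB_2}\times\Sigma$. These balls do not meet $\p\BB_3\times\Sigma$, and the estimate follows.
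\end{proof}

\subsection{Proof of Theorem \ref{subthm}}

Let $(\bar m,\bar P)$ be given by Lemma \ref{approx}, and put $s=2l+\frac12$ and $J=2l+3$. We solve \eqref{reform} in the form $m=\bar m+w$, $P=\bar P+v$. Let $\mc K$ be the set of radial pairs $(v,w)$ on $\overline{\BB_2}\times\Sigma$ such that
\[
w|_{t=0}=0,\qquad \|v\|_{s+2}\le\e^J,\qquad \|w\|_{s+1}+\|w_t\|_s\le C_1\e^J .
\]
The constant $C_1$ is fixed in Step 2. Constants $C_*$ may depend on $C_1$, and constants $C$ do not. We take $\e$ small in terms of $C_1$. The set $\mc K$ is convex, and it is compact in the uniform topology.

{\it Step 1. The equation for the pressure.} For $(v,w)\in\mc K$, write
\[
\e^2\tilde{\mc Q}(m,P)=\mc Lv+\mc R,\qquad \e\mc B(m,P)=\e\p_{\nu_0}v+\mc S .
\]
We claim that
\begin{equation}\label{RS}
\|\mc R\|_s+\|\mc S\|_{s+1}\le C_*\e^{J+1}.
\end{equation}
Let $\bar G$ be the value of $G$ at $(\bar m,\bar P)$. Since $\p_x=-\e^{-2}\p_t$, \eqref{Qtilde} gives
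\begin{align*}
\mc R={}&\Big(\frac{a^{xx}(m)}{\e^2t}-\alpha\Big)tv_{tt}-\frac{2a^{xy}(m)}{\e t}\cdot\hat\nabla(tv_t)+\big(a^{yy}(m)-g_\Sigma^{-1}\big):\hat\nabla^2v\\
&+\e^2\big(a(m)-a(\bar m)\big):\p^2\bar P+\big\{\e^2(G-\bar G)-2\alpha v_t\big\}+\e^2\tilde{\mc Q}(\bar m,\bar P).
\end{align*}
The difference $a(m)-a(\bar m)$ is a smooth function of $(x,y,w)$ times $w$. By \eqref{calc}, both this difference and its quotient by $t$ are bounded by $C_*\e^J$ in $\|\cdot\|_s$. In view of \eqref{at0} and \eqref{alpha}, the three coefficients in the first line have norms at most $C_*\e$. By \eqref{calc} again, the first four terms are bounded by $C_*\e^{J+1}$.

For the fifth term, the increments of the arguments of $G$ satisfy
\[
\|v_x\|_s\le C\e^{J-2},\qquad \|w\|_s+\|\nabla_yw\|_s+\|\nabla_yv\|_s\le C_*\e^{J-1}.
\]
By \eqref{alpha}, the term of $\e^2(G-\bar G)$ which is linear in $v_x$ is $(2\alpha+O(x))v_t$. The other linear terms are bounded by $C_*\e^{J+1}$, and the Taylor remainder is bounded by $C_*\e^{2J-2}\le C_*\e^{J+1}$. The last term of $\mc R$ is $O(\e^\infty)$ by Lemma \ref{approx}.

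Since $xv_x=tv_t$, the boundary term is
\[
\mc S=\e\,\frac{\nu^x}{x}\,tv_t+(\nu'-\nu_0)\cdot\hat\nabla v-\e\big(\langle\nabla_m\nu,m\rangle-\langle\nabla_{\bar m}\nu,\bar m\rangle\big)+\e\mc B(\bar m,\bar P).
\]
Here $\nu^x$ and $\nu'-\nu_0$ are $O(x)$. So each term is bounded by $C_*\e^{J+1}$ in $\|\cdot\|_{s+1}$, and \eqref{RS} follows.

Let $v^+$ be the solution of \eqref{lin} with these data, restricted to $\overline{\BB_2}\times\Sigma$. By Lemma \ref{schauder}, $\|v^+\|_{s+2}\le C_*\e^{J+1}\le\e^J$.

{\it Step 2. The transport equation.} With $b=b(\Pi m)$ and $\mc F=\mc F(m,P)$, define $w^+$ by
\[
\p_x(\bar m+w^+)+b\cdot\nabla_y(\bar m+w^+)=\mc F,\qquad w^+|_{x=0}=0 .
\]
No condition is needed on the wall, because $b$ is tangent to $\p\Sigma$. In the new variables,
\begin{equation}\label{wplus}
w^+_t-\e b\cdot\hat\nabla w^+=\mc F_1v_t+F_*,\qquad
F_*=-\e\mc F_2\hat\nabla v-\e^2\big(\mc F(m,\bar P)-\p_x\bar m-b\cdot\nabla_y\bar m\big).
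\end{equation}
Since $\Pi\bar m=\bar m$, the last bracket vanishes to infinite order at $x=0$ when $w=0$. Hence $\|F_*\|_{s+1}\le C_*\e^{J+1}$. Also $\|b\|_{s+1}+\|\mc F_1\|_{s+1}\le C$.

Let $\Gamma(\tau)=\Gamma(\tau;z,y)\in\Sigma$ solve
\[
\frac{d\Gamma}{d\tau}=-2\tau|z|^2\e^2\,b(\tau z,\Gamma),\quad 0\le\tau\le1,\qquad \Gamma(1)=y .
\]
In the variables $(z,\hat y)$ the right hand side has $C^{s+1}$ norm $O(\e)$, and $s+1>1$. So composition with the map $(z,y)\mapsto(\tau z,\Gamma(\tau))$ is bounded in $\|\cdot\|_{s+1}$, uniformly in $\tau$ and $\e$. Integrating \eqref{wplus} along these curves gives
\[
w^+(z,y)=\int_0^1\Big\{z\cdot(\nabla_zv)\,\mc F_1+2\tau|z|^2F_*\Big\}\,d\tau ,
\]
where $\nabla_zv$, $\mc F_1$ and $F_*$ are evaluated at $(\tau z,\Gamma(\tau))$. Therefore $\|w^+\|_{s+1}\le C\e^J+C_*\e^{J+1}$. By \eqref{wplus} and \eqref{calc}, $\|w_t^+\|_s$ obeys a bound of the same form. So we can fix $C_1$ such that $(v^+,w^+)\in\mc K$ for all small $\e$.

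{\it Step 3. The fixed point.} The map $(v,w)\mapsto(v^+,w^+)$ sends $\mc K$ into itself, and it is continuous. Indeed, a uniformly convergent sequence in $\mc K$ converges in $C^2$ in the variables $(t,y)$, by \eqref{calc} and compactness. So every limit point of the images solves the two limiting linear problems, and their solutions are unique. By Schauder's fixed point theorem there is a fixed point $(v,w)\in\mc K$.

Repeated use of \eqref{calc} shows that $\p_t^i\hat\nabla^j(v,w)$ is continuous and bounded by $C_*\e^J$ for $2i+j\le2l$. In the original variables, $(v,w)$ is therefore of class $C^l$, with norm at most $C_*\e^{J-2l}=C_*\e^3$. For $-\e^2\le x\le0$ we have $\chi=1$, so \eqref{reform} holds there. Lemma \ref{equiv} completes the proof. \qed

\section{The existence of smooth transonic flows with nonzero vorticity}\label{sup}

We now continue the flow into $x>0$. Let $U=(\zeta,u)$ with $\zeta=c/\beta$. For $V=(\xi,w)$, put
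\[
\mc E(U)V=\big(u\cdot\nabla\xi+c\dv w,\ \ u\cdot\nabla w+c\nabla\xi\big).
\]
This expression is bilinear in $(U,V)$, and the Euler equations read $\mc E(U)U=0$. The operator $\mc E(U)$ is a symmetric system. Its matrix in the direction ${\bf n}$ is
\begin{equation}\label{symbol}
\begin{pmatrix}u\cdot{\bf n}&c\,{\bf n}^T\\ c\,{\bf n}&(u\cdot{\bf n})I\end{pmatrix},
\end{equation}
whose least eigenvalue is $u\cdot{\bf n}-c|{\bf n}|$. We call $V$ \emph{tangent} if $w\cdot\nu=0$ on $W$.

\subsection{The weighted energy estimates in the supersonic region}

Let $0<\delta\le\min(1,x_0)$ and $\mu\ge1$. With $\p^i$ running over the derivatives of order $i$, define
\[
\|V\|_{j,\mu}^2=\sum_{i\le j}\int_{\{0<x<\delta\}}x^{-2\mu}|\p^iV|^2 .
\]
If $V$ is smooth and vanishes near $x=0$, then
\begin{equation}\label{sobhardy}
\|V\|_{C^{j-2}}\le C\|V\|_{j,\mu}\quad(j\ge2),\qquad \mu\|V\|_{j-1,\mu}\le C\|V\|_{j,\mu}\quad(j\ge1),
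\end{equation}
with $C$ independent of $\delta$ and $\mu$. The first bound is Sobolev's inequality for the extension of $V$ by zero to $x<0$. The second follows from Hardy's inequality $\int_0^\delta x^{-2\mu-2}\phi^2\le\frac4{(2\mu+1)^2}\int_0^\delta x^{-2\mu}\phi_x^2$.

We use the following result on characteristic boundary problems \cite{Gues,Sec}; see also \cite{Rau}. It is local in $y$ by the finite speed of propagation, so it holds on a compact manifold with boundary.

\medskip
{\it Consider a linear symmetric system with $C^\infty$ coefficients on $[\tau,\delta]\times\Sigma$, in which the matrix of $\p_x$ is positive definite. Suppose that the boundary matrix has constant rank on $[\tau,\delta]\times\p\Sigma$, and that the boundary condition confines the unknown to a smooth maximal nonnegative subspace of that matrix. If the source is $C^\infty$ and vanishes for $x\le2\tau$, then there is a unique $C^\infty$ solution which vanishes for $x\le2\tau$.}

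\begin{lemma}\label{hyp}
Let $K\ge4$ be an integer and $M_0\ge1$. There are constants $C,\mu_0,\delta_0>0$, depending only on $K$, $M_0$, $\gamma$ and the nozzle, such that the following holds for $\mu\ge\mu_0$ and $0<2\tau<\delta\le\delta_0$. Let $\tilde U=U^\flat+V^\flat$, where $U^\flat$ and $V^\flat$ are smooth and tangent on $[0,\delta]\times\Sigma$ and $V^\flat$ vanishes near $x=0$. Suppose that
\begin{equation}\label{coef}
\begin{cases}
\|U^\flat\|_{C^{K+1}}\le M_0,\qquad \|V^\flat\|_{K,\mu}\le1,\\
\tilde c\ge1/M_0,\qquad \tilde u^x-\tilde c\,|\nabla x|\ge x/M_0,\qquad |\tilde u'|\le M_0x\qquad\text{for }x\ge\tau .
\end{cases}
\end{equation}
If $F$ is smooth and vanishes for $x\le2\tau$, then $\mc E(\tilde U)V=F$ has a unique smooth tangent solution which vanishes for $x\le2\tau$, and
\begin{equation}\label{hypest}
\mu\|V\|_{0,\mu}\le C\|F\|_{0,\mu},\qquad \mu\|V\|_{K,\mu}\le C\|F\|_{K,\mu}.
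\end{equation}
\end{lemma}

\begin{proof}
For ${\bf n}=\nabla x$ and $x\ge\tau$, the matrix \eqref{symbol} is at least $x/M_0$. For ${\bf n}=\nu$ on $W$, it has one positive and one negative eigenvalue, and the others are zero. Its quadratic form vanishes on the $n$-dimensional space $\{w\cdot\nu=0\}$, which is therefore maximal nonnegative. So the solution exists by the result quoted above. It remains to prove \eqref{hypest}.

{\it Step 1. The basic estimate.} Multiply the equation by $x^{-2\mu}V$ and integrate by parts. The integral over the wall vanishes, and the integral over $\{x=\delta\}$ is nonnegative. Differentiating the weight produces the factor $\mu/x$ in front of a matrix which is at least $x/M_0$. Since $\tilde U$ is bounded in $C^1$,
\[
\Big(\frac\mu{M_0}-C\Big)\|V\|_{0,\mu}^2\le\|F\|_{0,\mu}\|V\|_{0,\mu}.
\]
This gives the first bound in \eqref{hypest}.

To treat commutators, we note that for $j\in\{K-1,K\}$,
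\begin{equation}\label{prod}
\|\p^i\tilde U\,\p^{i'}V\|_{0,\mu}\le C\|V\|_{j,\mu}\qquad\text{if }i,i'\le j\text{ and }i+i'\le j+1 .
\end{equation}
Indeed, $\p^iU^\flat$ is bounded, and so is $\p^iV^\flat$ when $i\le K-2$. If $i\ge K-1$, then $i'\le j-2$. In that case $|\p^{i'}V|\le C\|V\|_{j,\mu}$ by \eqref{sobhardy}, and $\|\p^iV^\flat\|_{0,\mu}\le1$.

{\it Step 2. The derivatives in $x$ and the vorticity.} Let $Z$ be the operator which applies $\p_x$ to the components $(\xi,w^x,w')$ of $V$. It preserves tangency. The commutator $[\mc E(\tilde U),Z^K]V$ is a sum of products as in \eqref{prod}, with $j=K$, multiplied by fixed smooth functions. Step 1 applied to $Z^KV$ gives
\begin{equation}\label{ZK}
\mu\|Z^KV\|_{0,\mu}\le C\big(\|F\|_{K,\mu}+\|V\|_{K,\mu}\big).
\end{equation}
Let $\omega=\curl w$. Taking the curl of the second equation shows that $\tilde u\cdot\nabla\omega$ is a sum of first derivatives of $F$ and of products $\p\tilde U\,\p V$. We differentiate this transport equation up to $K-1$ times and argue as in Step 1. No boundary condition is needed, since $\tilde u$ is tangent to $W$. Using \eqref{prod} with $j=K$, we get
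\begin{equation}\label{vort}
\mu\|\omega\|_{K-1,\mu}\le C\big(\|F\|_{K,\mu}+\|V\|_{K,\mu}\big).
\end{equation}

{\it Step 3. The derivatives in $y$.} Recall that the metric is $dx^2+g_\Sigma+O(x)$, and that $|\tilde u'|\le M_0x$ on the support of $V$. The two equations for $V$ and the definition of $\omega$ therefore express the four quantities
\[
\tilde c\,\dv_\Sigma w',\qquad \tilde c\,\nabla_\Sigma\xi,\qquad \nabla_\Sigma w^x,\qquad \curl_\Sigma w'
\]
as linear combinations of $F$, $\omega$, $V$, $ZV$ and $\nabla_yV$. (The last quantity is absent if $n=2$.) The coefficients of $F$ and $\omega$ are fixed smooth functions. The other coefficients are affine in $\tilde U$, and those of $\nabla_yV$ are bounded by $C\delta$ on the support of $V$.

For $0\le j\le K$, put $I_j=\|\nabla_y^{K-j}Z^jV\|_{0,\mu}$. For $j<K$, apply $\nabla_y^{K-1-j}Z^j$ to the four relations. The terms in which a coefficient is differentiated are bounded by $C\|V\|_{K-1,\mu}$, by \eqref{prod} with $K-1$ in place of $j$. On each slice, the field $\phi=\p_x^jw'$ is tangent to $\p\Sigma$, so it satisfies the elliptic estimate \cite[Chapter 5]{Tay}
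\[
\|\phi\|_{H^{i+1}(\Sigma)}\le C\big(\|\dv_\Sigma\phi\|_{H^i(\Sigma)}+\|\curl_\Sigma\phi\|_{H^i(\Sigma)}+\|\phi\|_{L^2(\Sigma)}\big).
\]
Integrating in $x$ with the weight, we obtain
\[
I_j\le C\big(I_{j+1}+\delta I_j+\|F\|_{K-1,\mu}+\|\omega\|_{K-1,\mu}+\|V\|_{K-1,\mu}\big).
\]
For small $\delta_0$ the term $\delta I_j$ is absorbed. Downward induction on $j$ then gives
\[
\|V\|_{K,\mu}\le C\big(\|Z^KV\|_{0,\mu}+\|F\|_{K-1,\mu}+\|\omega\|_{K-1,\mu}+\|V\|_{K-1,\mu}\big).
\]
By \eqref{sobhardy}, \eqref{ZK} and \eqref{vort}, it follows that $\mu\|V\|_{K,\mu}\le C(\|F\|_{K,\mu}+\|V\|_{K,\mu})$. For large $\mu_0$ this is the second bound in \eqref{hypest}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $K=k+2$, and let $\bar U$ be the state which corresponds to the pair $(\bar m,\bar P)$ of Theorem \ref{subthm}. The parameters will be chosen in the order $M_0$, $\theta$, $\mu$, $l$, $\e$, $\delta$.

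{\it Step 1. Extension of the subsonic flow.} Let $l\ge K+2$, and let $U_-$ be the $C^l$ flow on $[-\e^2,0]\times\Sigma$ given by Theorem \ref{subthm}. We extend each component $\phi$ of $U_--\bar U$ in the coordinates $(x,y)$ to $0<x\le\e^2$ by
\[
\phi(x,y)=\sum_{j=1}^{l+1}c_j\,\phi(-x/j,y),\qquad\text{where}\quad \sum_{j=1}^{l+1}c_j(-1/j)^i=1\quad\text{for }0\le i\le l .
\]
This gives a tangent state $U_e\in C^l(\Omega_{\e^2})$ which equals $U_-$ for $x\le0$ and satisfies $\|U_e-\bar U\|_{C^l}\le C_l\e^3$.

On $\Sigma$, both $u_e'$ and $u_e^x-c_e|\nabla x|$ vanish. Moreover, by \eqref{barprop} and the computation which gave \eqref{alpha},
\[
\p_x\big(\bar u^x-\bar c\,|\nabla x|\big)=\bar c\,\alpha/2>0\quad\text{on }\Sigma .
\]
Hence there is $M_0$, depending on $K$ and $\bar U$ but not on $l$, such that for $\e$ small in terms of $l$,
\[
\|U_e\|_{C^{K+1}}\le\frac{M_0}2,\qquad c_e\ge\frac2{M_0},\qquad u_e^x-c_e|\nabla x|\ge\frac{2x}{M_0},\qquad |u_e'|\le\frac{M_0x}2\qquad(0\le x\le\e^2).
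\]
By \eqref{sobhardy}, $|V^\flat|\le Cx\|V^\flat\|_{K,\mu}$. So there is $\theta\in(0,1]$, independent of $\mu$ and $l$, such that \eqref{coef} holds whenever
\begin{equation}\label{theta}
\|U^\flat-U_e\|_{C^{K+1}}\le\theta\tau,\qquad \|V^\flat\|_{K,\mu}\le\theta .
\end{equation}
Fix an integer $\mu\ge\mu_0$, large compared with the constants $C$ in Step 2, which depend only on $K$, $M_0$, $\gamma$ and the nozzle. Put $l=K+\mu+1$, and fix $\e$ so small that the above bounds hold, that $\p_xP<0$ on $\Sigma$ for the flow $U_-$, and that its density satisfies (iv).

The error $F_e=-\mc E(U_e)U_e$ is of class $C^{l-1}$ and vanishes for $x\le0$. So $|\p^iF_e|\le C_lx^\mu$ for $i\le K$ and $x\ge0$. We fix $\delta\le\min(\delta_0,\e^2)$ so small that $\|F_e\|_{K,\mu}\le\theta/2$.

{\it Step 2. The iteration.} For small $\tau>0$, choose a smooth tangent state $U^\tau$ with $\|U^\tau-U_e\|_{C^{K+1}}\le\theta\tau$, by smoothing $U_e$ and applying $\Pi$ to the velocity. Choose also smooth functions $F^\tau$ which vanish for $x\le2\tau$, such that $\|F^\tau\|_{K,\mu}\le\theta$ and $\|F^\tau-F_e\|_{K,\mu}\to0$ as $\tau\to0$. They are obtained by smoothing $F_e(x-3\tau,y)$. Put $V^0=0$, and use Lemma \ref{hyp} to define $V^{i+1}$ by
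\[
\mc E(U^\tau+V^i)V^{i+1}=F^\tau-\mc E(V^i)U^\tau .
\]
The right hand side contains no derivative of $V^i$. If $\|V^i\|_{K,\mu}\le\theta$, then \eqref{theta} holds with $U^\flat=U^\tau$ and $V^\flat=V^i$, and \eqref{hypest} gives $\|V^{i+1}\|_{K,\mu}\le C\theta/\mu\le\theta$. So all the iterates are smooth and tangent, vanish for $x\le2\tau$, and obey this bound. The differences satisfy
\[
\mc E(U^\tau+V^i)(V^{i+1}-V^i)=-\mc E(V^i-V^{i-1})(U^\tau+V^i),
\]
and hence
\[
\|V^{i+1}-V^i\|_{0,\mu}\le\frac C\mu\|V^i-V^{i-1}\|_{0,\mu}\le\frac12\|V^i-V^{i-1}\|_{0,\mu}.
\]
We extend the $V^i$ by zero to $x<0$. They are bounded in $H^K(\Omega_\delta)$, which embeds compactly in $C^k(\Omega_\delta)$. So they converge in $C^k$ to a tangent limit $V^\tau$, with $\|V^\tau\|_{K,\mu}\le\theta$ and
\[
\mc E(U^\tau+V^\tau)V^\tau+\mc E(V^\tau)U^\tau=F^\tau\qquad\text{for }0\le x\le\delta .
\]

{\it Step 3. Conclusion.} Along a sequence $\tau\to0$, the $V^\tau$ converge in $C^k(\Omega_\delta)$ to a tangent limit $V$ which vanishes for $x\le0$. By bilinearity, $U=U_e+V$ satisfies
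\[
\mc E(U)U=F_e+\mc E(U_e)U_e=0 .
\]
Its sound speed is positive by \eqref{coef}. Thus $U$ is a $C^k$ solution of \eqref{euler} in $\Omega_\delta$, and it equals $U_-$ for $x\le0$. In particular $u=cN$ and $\p_xP<0$ on $\Sigma$, and (iv) holds. By \eqref{onSigma}, $\p_x|m|^2>0$ and $u\cdot\nabla|u|>0$ on $\Sigma$. After decreasing $\delta$ we obtain (i) and (ii). Property (iii) follows from Proposition \ref{nec}(b). \qed

\section{The uniqueness and the stability}\label{uni}

We prove Theorem \ref{stab} by the relative energy method of Dafermos \cite{Daf}, with an exponential weight of the kind used by Kuz'min \cite{Kuz}. In this section $t$ is the time, and a bar refers to the given steady flow. Put $w=u-\bar u$ and
\[
E=\frac{p-\bar p-\bar c^2(\rho-\bar\rho)}{\gamma-1},\qquad \mc H=\frac12\rho|w|^2+E .
\]
With the enthalpy $h=c^2/(\gamma-1)$, the equations for the two flows give
\begin{align*}
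\p_t\big(\tfrac12\rho|w|^2\big)+\dv\big(\tfrac12\rho|w|^2u\big)&=-\rho w\cdot\nabla(h-\bar h)-\rho\langle\nabla_w\bar u,w\rangle,\\
\p_tE+\dv(E\bar u)&=-(h-\bar h)\dv(\rho w)-(\gamma-1)E\dv\bar u .
\end{align*}
Adding them and using $\rho(h-\bar h)=E+p-\bar p$, we obtain
\begin{equation}\label{rel}
\p_t\mc H+\dv\mc J+\mc D=0,\qquad \mc J=\mc Hu+(p-\bar p)w,\qquad \mc D=\rho\langle\nabla_w\bar u,w\rangle+(\gamma-1)E\dv\bar u .
\end{equation}
The flux $\mc J$ is tangent to $W$. Let $\xi=\bar c(\rho-\bar\rho)/\bar\rho$ and $V=(\xi,w)$. Up to errors $O(|V|^3)$, the quantities $\mc H$, $\mc J\cdot\nabla x$ and $\mc D$ equal the quadratic forms
\[
\frac{\bar\rho}2|V|^2,\qquad \mc J_2=\frac{\bar\rho}2\big(\bar u^x|V|^2+2\bar c\,\xi w^x\big),\qquad \mc D_2=\bar\rho\langle\nabla_w\bar u,w\rangle+\beta\bar\rho\,\xi^2\dv\bar u .
\]
We use an elementary fact. Let $Q_1\ge0$ and $Q_2$ be quadratic forms which depend continuously on a point of a compact set. If $Q_2$ is positive definite on the kernel of $Q_1$, then $\mu Q_1+Q_2$ is uniformly positive definite for large $\mu$.

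{\it The interior.} On $\Sigma$, the form $\mc J_2=\frac12\bar\rho\bar c\big((\xi+w^x)^2+|w'|^2\big)$ is nonnegative, and its kernel is $\{w=-\xi N\}$. There $\langle\nabla_N\bar u,N\rangle=\dv\bar u=\bar cA$, so on the kernel $\mc D_2=\frac{\gamma+1}2\bar\rho\bar cA\,\xi^2$. Since $A>0$, we can fix $\mu$ such that $\mu\mc J_2+\mc D_2$ is positive definite on $\Sigma$. By continuity, for small $\delta$ and $\eta_0$ there is $\omega_0>0$ such that
\[
\mu\,\mc J\cdot\nabla x+\mc D\ge\omega_0\mc H\qquad\text{in }\Omega_\delta .
\]

{\it The exit.} The function $\bar u^x-\bar c|\nabla x|$ vanishes on $\Sigma$, and its $x$-derivative there is $(1+\beta)\bar cA>0$. So $\mc J_2$ is positive definite on $\{x=\delta\}$, and $\mc J\cdot\nabla x\ge0$ there if $\eta_0$ is small.

{\it The entrance.} Let $\mc T=(B-\bar B,\,u/|u|-\bar u/|\bar u|)$, and let $\mc T_1V$ be its linearization in $V$. If $\mc T_1V=0$, then $w=r\bar u/|\bar u|$ and $\xi=-|\bar m|r$ for some $r\in\R$, and
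\[
\mc J_2=\tfrac12\bar\rho\,\bar u^x\big(|\bar m|^2-1\big)r^2 .
\]
This is negative for $r\ne0$ on $\{x=-\delta\}$, where the flow is subsonic. Hence $C|\mc T_1V|^2-\mc J_2$ is positive definite there for large $C$. For small $\eta_0$ it follows that $\mc J\cdot\nabla x\le C|\mc T|^2$ on $\{x=-\delta\}$.

Multiplying \eqref{rel} by $e^{-\mu x}$ and integrating over $\Omega_\delta$, we conclude that
\[
\frac d{dt}\int_{\Omega_\delta}e^{-\mu x}\mc H+\omega_0\int_{\Omega_\delta}e^{-\mu x}\mc H\le C\int_{\{x=-\delta\}}|\mc T|^2 .
\]
Since $\mc H$ is comparable to $|Y|^2$, Gronwall's inequality gives the estimate in Theorem \ref{stab}. For a steady flow with $\mc T=0$ at the entrance, the last inequality gives $\mc H=0$. This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BDX}
M. Bae, B. Duan and C. Xie. {\it The steady Euler-Poisson system and accelerating flows with transonic $C^1$-transitions.} Preprint.

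\bibitem{BdV}
H. Beir\~ao da Veiga. {\it On the barotropic motion of compressible perfect fluids.} Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 8 (1981), 317--351.

\bibitem{Bers}
L. Bers. {\it Mathematical aspects of subsonic and transonic gas dynamics.} Wiley, New York, 1958.

\bibitem{Daf}
C. M. Dafermos. {\it The second law of thermodynamics and stability.} Arch. Ration. Mech. Anal. 70 (1979), 167--179.

\bibitem{FS}
D. Fischer-Colbrie and R. Schoen. {\it The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature.} Comm. Pure Appl. Math. 33 (1980), 199--211.

\bibitem{Fra}
F. Frankl. {\it To the theory of the Laval nozzle.} Izv. Akad. Nauk SSSR Ser. Mat. 9 (1945), 387--422.

\bibitem{Fri}
K. O. Friedrichs. {\it Symmetric positive linear differential equations.} Comm. Pure Appl. Math. 11 (1958), 333--418.

\bibitem{GT}
D. Gilbarg and N. Trudinger. {\it Elliptic partial differential equations of second order.} 2nd ed., Springer, Berlin, 1983.

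\bibitem{Gues}
O. Gu\`es. {\it Probl\`eme mixte hyperbolique quasi-lin\'eaire caract\'eristique.} Comm. Partial Differential Equations 15 (1990), 595--645.

\bibitem{Kuz}
A. G. Kuz'min. {\it Boundary value problems for transonic flow.} Wiley, Chichester, 2002.

\bibitem{LSV}
S. Liberati, S. Sonego and M. Visser. {\it Unexpectedly large surface gravities for acoustic horizons?} Classical Quantum Gravity 17 (2000), 2903--2923.

\bibitem{Mor}
C. S. Morawetz. {\it On the non-existence of continuous transonic flows past profiles I.} Comm. Pure Appl. Math. 9 (1956), 45--68.

\bibitem{MP}
M. Munk and R. Prim. {\it On the multiplicity of steady gas flows having the same streamline pattern.} Proc. Nat. Acad. Sci. U.S.A. 33 (1947), 137--141.

\bibitem{OS}
M. Ohnawa and M. Suzuki. {\it Asymptotic stability of transonic steady nozzle flows.} arXiv:2610.33951.

\bibitem{Rau}
J. Rauch. {\it Symmetric positive systems with boundary characteristic of constant multiplicity.} Trans. Amer. Math. Soc. 291 (1985), 167--187.

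\bibitem{RV}
A. Ros and E. Vergasta. {\it Stability for hypersurfaces of constant mean curvature with free boundary.} Geom. Dedicata 56 (1995), 19--33.

\bibitem{Sch}
S. Schochet. {\it The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit.} Comm. Math. Phys. 104 (1986), 49--75.

\bibitem{Sec}
P. Secchi. {\it The initial boundary value problem for linear symmetric hyperbolic systems with characteristic boundary of constant multiplicity.} Differential Integral Equations 9 (1996), 671--700.

\bibitem{Tay}
M. E. Taylor. {\it Partial differential equations I. Basic theory.} 2nd ed., Springer, New York, 2011.

\bibitem{WaX16}
C. Wang and Z. Xin. {\it On sonic curves of smooth subsonic-sonic and transonic flows.} SIAM J. Math. Anal. 48 (2016), 2414--2453.

\bibitem{WaX19}
C. Wang and Z. Xin. {\it Smooth transonic flows of Meyer type in de Laval nozzles.} Arch. Ration. Mech. Anal. 232 (2019), 1597--1647.

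\bibitem{Wei}
A. Weinstein. {\it Generalized axially symmetric potential theory.} Bull. Amer. Math. Soc. 59 (1953), 20--38.

\bibitem{WeX23}
S. Weng and Z. Xin. {\it Smooth transonic flows with nonzero vorticity to a quasi two dimensional steady Euler flow model.} arXiv:2309.07468.

\bibitem{WeX24}
S. Weng and Z. Xin. {\it Some three dimensional smooth transonic flows for the steady Euler equations with an external force.} arXiv:2404.18110.

\bibitem{WXY}
S. Weng, Z. Xin and H. Yuan. {\it On some smooth symmetric transonic flows with nonzero angular velocity and vorticity.} Math. Models Methods Appl. Sci. 31 (2021), 2773--2817.

\bibitem{WY}
S. Weng and W. Yang. {\it Three-dimensional smooth transonic spiral flows with nontrivial vorticity in annular cylinders.} arXiv:2612.12721.

\end{thebibliography}
\end{document}
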